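\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Beta}{\mathrm{Beta}}

\begin{document}
\title[The Jacobi ensemble and the position of the maximum]{Relations between the
Jacobi ensemble and multiplicative chaos, and the position of the maximum of a
log-correlated process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that normalised Gaussian multiplicative chaos on an interval, with the
weight $x^a(1-x)^b$, is an analytic continuation of the Jacobi $\beta$-ensemble
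in $\beta$ and in the number of eigenvalues. Its canonical moments are
independent beta variables, throughout the subcritical phase and at the critical
point. This determines the limiting law of the position of the maximum of the
underlying log-correlated Gaussian process, and proves the formulas for its
positive integer moments conjectured by Fyodorov and Le Doussal. In the absence
of a weight the second and fourth moments are $17/50$ and $311/1470$. For the
Gaussian weight on the line, the normalised chaos is identified with the spectral
measure of the semi-infinite Dumitriu--Edelman matrix.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}
By a 1939 result of L\'evy \cite{Le39}, the point at which a Brownian path on
$[0,1]$ is highest has the arcsine density $1/(\pi\sqrt{x(1-x)})$. The same
question can be asked of the centred Gaussian process with covariance
\begin{equation}\label{1.1}
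\E\, X(x)X(y)=-\log|x-y|.
\end{equation}
Up to an additive constant, this is fractional Brownian motion with Hurst index
zero. It also describes the fluctuations of the logarithm of the GUE
characteristic polynomial \cite{FKS16}. Since $X$ is only a distribution, it must
be replaced by a smooth version $X_\epsilon$ with resolution $\epsilon$. One then
asks for the $\epsilon\to0$ law of the point $x_\epsilon\in[0,1]$ which maximises
\begin{equation}\label{1.2}
X_\epsilon(x)+\frac1{\sqrt2}\log w(x),\qquad w(x)=x^a(1-x)^b .
\end{equation}
The exponents $a,b$ are referred to as edge charges. The case $a=b=0$ is the
direct analogue of L\'evy's problem.

Random matrix theory enters through Kahane's multiplicative chaos \cite{Ka85}.
For $0<g\le1$ this is the random measure $M_g$ obtained as the limit of constant
multiples of $e^{\sqrt{2g}X_\epsilon(x)}dx$, with $g=1$ being the critical value.
The partition function and the Gibbs measure on $[0,1]$ are
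\begin{equation}\label{1.3}
\cZ=\int_0^1w\,dM_g,\qquad \mu(dx)=\frac{w(x)M_g(dx)}{\cZ}.
\end{equation}
For a positive integer $N$ and small $g$, the moment $\E\cZ^N$ is the integral
over $[0,1]^N$ of
\begin{equation}\label{1.4}
\prod_{l=1}^Nw(x_l)\prod_{1\le j<k\le N}|x_k-x_j|^\beta
\end{equation}
with $\beta=-2g$. For $\beta>0$, (\ref{1.4}) is proportional to the eigenvalue
density of the Jacobi $\beta$-ensemble. By treating $N$ as a continuous variable,
Fyodorov, Le Doussal and Rosso \cite{FLR09} and Ostrovsky \cite{Os09} predicted
the law of $\cZ$; for the circle the corresponding prediction is due to Fyodorov
and Bouchaud \cite{FB08}. Proofs were given by Remy and Zhu \cite{RZ20} and by
Remy \cite{Re20}, respectively.

The position of the maximum was taken up by Fyodorov and Le Doussal \cite{FLD16}.
Let $J_k(N,\beta,a,b)$ denote the average of $N^{-1}\sum_l x_l^k$ in the Jacobi
ensemble. It is a rational function of its four arguments. Their conjectures are
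that, for $k=1,2,\dots$,
\begin{align}
\E\int_0^1x^k\,\mu(dx)&=J_k(0,-2g,a,b),\label{1.5}\\
\lim_{\epsilon\to0}\E\,x_\epsilon^k&=J_k(0,-2,a,b).\label{1.6}
\end{align}
The first comes from the replica limit $N\to0$. The second requires in addition a
hypothesis on the freezing of self-dual quantities at $g=1$. Related predictions
for the Gaussian weight had been made in the context of Burgers turbulence
\cite{FLR10}.

To our knowledge neither (\ref{1.5}) nor (\ref{1.6}) has been proved. Madaule,
Rhodes and Vargas \cite{MRV16} showed that the low temperature Gibbs measures are
governed by the critical chaos, but this does not give their law. The formula of
\cite{RZ20} concerns the total mass. The earlier result closest to ours is that
of Chhaibi and Najnudel \cite{CN19}: normalised chaos on the circle has
independent Verblunsky coefficients, distributed as in the Killip--Nenciu model
\cite{KN04} of the circular $\beta$-ensemble (for recent work drawing on the
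circular theory, see \cite{CMNN26}). In that setting the position of the maximum
is uniform by symmetry.

Our approach is suggested by the work of Forrester and Rahman \cite{FR21}. They
observed that averages of polynomials in the Jacobi ensemble, when continued in
$a,b$ beyond the range where the integrals converge, become averages in a
different ensemble, namely the Cauchy ensemble. Moment recurrences can thereby be
carried from one to the other. Here we continue in $\beta$ and $N$ as well, and
the second ensemble is the chaos. In Section \ref{S2} we show that the mixed
moments of $\mu$ satisfy a recurrence which determines them, and that this is the
continuation of a recurrence for the spectral measure of the Jacobi ensemble. The
outcome is the full law of $\mu$ (Proposition \ref{P2.4}). Its canonical moments
$p_1,p_2,\dots$ are independent, with
\begin{equation}\label{1.7}
p_{2j-1}\sim\Beta\Big(1+\frac{j+a}g,\,1+\frac{j+b}g\Big),\qquad
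p_{2j}\sim\Beta\Big(\frac jg,\,2+\frac{j+1+a+b}g\Big).
\end{equation}
This holds for all $0<g\le1$ and $a,b>-1-g$, and it implies (\ref{1.5}). We also
obtain the joint law of $\mu$ and $\cZ$.

In Section \ref{S3} we prove (\ref{1.6}) for $a,b\ge0$, with $X_\epsilon$ defined
by a smooth cut-off of the small scales. The limit of $x_\epsilon$ is a point
drawn from the random measure (\ref{1.7}) with $g=1$. Section \ref{S4} gives the
corresponding results for the Gaussian and Laguerre weights. In \cite{FLD16} the
case $a=b=1$ of (\ref{1.6}) is further predicted to apply to the GUE
characteristic polynomial. That is a universality statement, and we do not prove
it.

\section{Relating multiplicative chaos and the Jacobi $\beta$-ensemble}\label{S2}
\subsection{Canonical moments}
Let $\mu$ be a probability measure on $[0,1]$ with moments $m_k=\int x^k\,d\mu$.
Its canonical moments $p_k$ are specified by
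\begin{equation}\label{2.1}
\sum_{k\ge0}m_kz^k=\cfrac1{1-\cfrac{\zeta_1z}{1-\cfrac{\zeta_2z}{1-\cdots}}}\,,
\qquad \zeta_1=p_1,\quad\zeta_k=(1-p_{k-1})p_k .
\end{equation}
We use the following standard facts \cite{DS97}. Measures of infinite support
correspond bijectively to sequences with all $p_k\in(0,1)$. The moment $m_k$ is a
polynomial in $p_1,\dots,p_k$, and conversely $m_1,\dots,m_k$ determine $p_k$.
The Jacobi matrix of $\mu$ has diagonal and off-diagonal entries
\begin{equation}\label{2.2}
\zeta_{2j-2}+\zeta_{2j-1},\qquad(\zeta_{2j-1}\zeta_{2j})^{1/2}
\qquad(j\ge1,\ \zeta_0=0).
\end{equation}

Let $\kappa>0$, and let $y_1,\dots,y_N$ be drawn from (\ref{1.4}) with
$\beta=2\kappa$ and weight $w_0(x)=x^{a_0}(1-x)^{b_0}$. Independently, let
$\xi_1,\dots,\xi_N$ be independent gamma variables of shape $\kappa$. Set
\begin{equation}\label{2.3}
\Xi=\sum_{j=1}^N\xi_j\delta_{y_j},\qquad\mu_N=\Xi\Big/\sum_{j=1}^N\xi_j .
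\end{equation}
Killip and Nenciu \cite[Theorem 2 and \S5]{KN04} showed, in the language of real
Verblunsky coefficients, that the canonical moments $p_1,\dots,p_{2N-1}$ of
$\mu_N$ are independent, with
\begin{align*}
p_{2j-1}&\sim\Beta\big(\kappa(N-j)+a_0+1,\ \kappa(N-j)+b_0+1\big),\\
p_{2j}&\sim\Beta\big(\kappa(N-j),\ \kappa(N-j-1)+a_0+b_0+2\big).
\end{align*}
Here $\Beta(s,t)$ has density proportional to $p^{s-1}(1-p)^{t-1}$. In terms of
the new parameters
\begin{equation}\label{2.4}
g=-1/\kappa,\qquad n=-\kappa N,\qquad a=-a_0/\kappa,\qquad b=-b_0/\kappa,
\end{equation}
this reads $p_k\sim\Beta(s_k,t_k)$, where
\begin{equation}\label{2.5}
\begin{aligned}
s_{2j-1}&=1-n+\frac{j+a}g,&\qquad t_{2j-1}&=1-n+\frac{j+b}g,\\
s_{2j}&=\frac jg-n,&t_{2j}&=2-n+\frac{j+1+a+b}g .
\end{aligned}
\end{equation}

For general $(g,n,a,b)$, define a linear functional $\cE$ on polynomials in the
$p_k$ by
\begin{equation}\label{2.6}
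\cE\Big[\prod_kp_k^{l_k}\Big]=\prod_k\frac{(s_k)_{l_k}}{(s_k+t_k)_{l_k}},
\end{equation}
with $(s)_l$ the rising factorial. Through (\ref{2.1}), $\cE$ acts on
$\cP=\mathbb C[m_1,m_2,\dots]$. Its values are rational functions of $(g,n,a,b)$,
regular wherever $g\ne0$ and all $\mathrm{Re}\,(s_k+t_k)>0$. Since each weight in
$\mu_N$ has mean $1/N$ and is independent of the $y_j$, we have the identity of
rational functions
\begin{equation}\label{2.7}
\cE[m_k]=J_k(gn,-2/g,a/g,b/g)=J_k(n,-2g,a,b).
\end{equation}
The second equality is the known duality
$J_k(N,\beta,a,b)=J_k(-\beta N/2,4/\beta,-2a/\beta,-2b/\beta)$
\cite{DP12,FLD16}. It is not needed when $g=1$.

\subsection{A recurrence for the mixed moments}
Set $\sigma(x)=x(1-x)$ and $\tau(x)=(\sigma w)'/w=a+1-(a+b+2)x$. For a symmetric
polynomial $f(x_1,\dots,x_r)$, $r\ge1$, write $f_i=\sigma(x_i)\partial_if$ and
introduce the polynomials
\begin{gather*}
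Af=\sum_{i=1}^r\big(\sigma(x_i)\partial_i^2+\tau(x_i)\partial_i\big)f,\qquad
Bf=\sum_{1\le i<j\le r}\frac{f_i-f_j}{x_i-x_j},\\
Cf=\sum_{i=1}^r\frac{f_i-f_i|_{x_i=x_0}}{x_i-x_0}.
\end{gather*}
The last involves the extra variable $x_0$. Let $\langle\,\cdot\,\rangle$ denote
integration of every variable against $\mu$. On polynomials this is the linear
map $\prod_ix_i^{k_i}\mapsto\prod_im_{k_i}$, with $m_0=1$. Define
\begin{equation}\label{2.8}
\cH[f]=\langle Af\rangle-2g\langle Bf\rangle+g(r-n)\langle Cf\rangle\ \in\cP .
\end{equation}
This is a form of the differential operator for the multivariable Jacobi
polynomials \cite{La91} in which the number of variables $n$ is a free parameter.
As for that operator, the action is triangular.

\begin{proposition}\label{P2.1}
Let $g>0$, $a,b>-1-g$ and $\mathrm{Re}\,n=0$. Suppose a linear functional
$\mathcal L$ on $\cP$ satisfies $\mathcal L[\cH[f]]=0$ for every symmetric
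polynomial $f$. Then $\mathcal L$ is determined by $\mathcal L[1]$.
\end{proposition}

\begin{proof}
For a partition $\lambda_1\ge\cdots\ge\lambda_r\ge1$, set
$m_\lambda=\prod_im_{\lambda_i}$, and let $f_\lambda$ be the average of
$\prod_ix_i^{\lambda_i}$ over permutations of the variables. Assign degree $k$ to
$m_k$. The terms of $\cH[f_\lambda]$ of top degree $|\lambda|$ are obtained by
replacing $\sigma$ by $-x^2$ and $\tau$ by $-(a+b+2)x$.

From $A$ we get $-\sum_i\lambda_i(\lambda_i+a+b+1)\,m_\lambda$. In
$\langle Bf_\lambda\rangle$, each pair of parts $k\ge l$ has its factor $m_km_l$
replaced by
$$
-\Big\langle\frac{x^2\partial_x-y^2\partial_y}{x-y}\,\frac{x^ky^l+x^ly^k}2\Big\rangle
=-k\,m_km_l-\frac{k-l}2\sum_{s=l+1}^{k-1}m_sm_{k+l-s}.
$$
In $\langle Cf_\lambda\rangle$, each part $k$ has its factor $m_k$ replaced by
$$
-k\Big\langle\frac{x^{k+1}-y^{k+1}}{x-y}\Big\rangle=-2k\,m_k-k\sum_{s=1}^{k-1}m_sm_{k-s}.
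$$
Every term in these two sums over $s$ lowers the sum of the squares of the parts.
Hence
$$
\cH[f_\lambda]=-\omega_\lambda m_\lambda+\sum_\nu c_{\lambda\nu}m_\nu,\qquad
\omega_\lambda=\sum_{i=1}^r\lambda_i\big(\lambda_i+a+b+1+2g(i-n)\big),
$$
where each $\nu$ has either $|\nu|<|\lambda|$, or $|\nu|=|\lambda|$ and
$\sum\nu_i^2<\sum\lambda_i^2$. The assumptions give
$\mathrm{Re}\,\omega_\lambda\ge|\lambda|(a+b+2+2g)>0$, so $\mathcal L[m_\lambda]$
is determined by induction.
\end{proof}

The recurrence is solved by analytic continuation from the Jacobi ensemble.

\begin{proposition}\label{P2.2}
For every symmetric polynomial $f$ we have $\cE[\cH[f]]=0$, as an identity of
rational functions of $(g,n,a,b)$.
\end{proposition}

\begin{proof}
It suffices to prove this at the points (\ref{2.4}) with $\kappa>1$,
$a_0,b_0>0$ and $N$ a large integer, since a rational function vanishing at all
of these is zero. At such points $\cE[\cH[f]]$ is the expectation of $\cH[f]$
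evaluated on $\mu_N$. By polarisation we may take $f=u(x_1)\cdots u(x_r)$, with
$u$ a real polynomial such that $|u|<1$ on $[0,1]$.

The total mass of $\Xi$ is a gamma variable of shape $\kappa N$, independent of
$\mu_N$. Thus $\E\int F\,d\Xi^{\otimes r}=(\kappa N)_r\,\E\langle F\rangle$ for a
polynomial $F$ in $r$ variables. As $r-n=\kappa N+r$, it follows that
$$
T_r:=(\kappa N)_r\,\E\,\cH[f]
=\E\Big[\int\Big(Af+\frac2\kappa Bf\Big)d\Xi^{\otimes r}
-\frac1\kappa\int Cf\,d\Xi^{\otimes(r+1)}\Big].
$$
Set $\phi=1-u$ and $v=\sigma u'/\phi$. Summing over $r$ gives
\begin{multline*}
\sum_{r\ge1}\frac{T_r}{r!}=\E\,e^{\int u\,d\Xi}\Big[\int(\sigma u''+\tau u')\,d\Xi\\
-\frac1\kappa\iint\phi(x)\phi(y)\frac{v(x)-v(y)}{x-y}\,\Xi(dx)\Xi(dy)\Big].
\end{multline*}
Now average over the $\xi_j$. The exponential has mean
$\prod_j\phi(y_j)^{-\kappa}$, and under the measure weighted by it the variables
$\xi_j\phi(y_j)$ are independent gamma variables of shape $\kappa$. The right
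hand side is therefore the average of $\prod_j\phi(y_j)^{-\kappa}$ times
\begin{equation}\label{2.9}
\sum_j\Big(\kappa\frac{\sigma u''+\tau u'}\phi-(\kappa+1)v'\Big)(y_j)
-\kappa\sum_{i\ne j}\frac{v(y_i)-v(y_j)}{y_i-y_j}.
\end{equation}
We have $\tau=\sigma'-\sigma w_0'/(\kappa w_0)$ and
$v'=(\sigma u')'/\phi+vu'/\phi$. Consequently the summand in the first sum equals
$-v'-v\,(\log(w_0\phi^{-\kappa}))'$. So, with
$$
W=\prod_jw_0(y_j)\phi(y_j)^{-\kappa}\prod_{i<j}|y_i-y_j|^{2\kappa},
$$
the product of (\ref{2.9}) and $W$ is $-\sum_j\partial_{y_j}(v(y_j)W)$. This
integrates to zero over $[0,1]^N$, because $v(0)=v(1)=0$. Hence
$\sum_rT_r/r!=0$. Since $T_r$ is homogeneous of degree $r$ in $u$, each $T_r$
vanishes.
\end{proof}

\subsection{The recurrence for the chaos}
We work with two regularisations of (\ref{1.1}).

(i) \emph{Mollification.} Let $X$ have covariance (\ref{1.1}) on $(-1,2)$. Let
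$X_\epsilon$ be its convolution with $\epsilon^{-1}\rho(\cdot/\epsilon)$, where
$\rho$ is a smooth even probability density of compact support.

(ii) \emph{Cut-off of the small scales.} Let $R\ge0$ be a smooth, even, positive
definite function of compact support with $R(0)=1$. On $\R$ set
$X_\epsilon=X_\epsilon^*+Y$, where the summands are independent centred Gaussian
processes with covariances
\begin{equation}\label{2.10}
\int_1^{1/\epsilon}R(u(x-y))\frac{du}u,\qquad
\int_0^1\big(R(u(x-y))-R(ux)-R(uy)+1\big)\frac{du}u .
\end{equation}
For $|x-y|/\epsilon$ large, $X_\epsilon(x)-X_\epsilon(y)$ has variance
$2\log(|x-y|/\epsilon)$ plus a constant. Thus $X_\epsilon$ regularises
(\ref{1.1}) up to the addition of a random constant, which affects neither $\mu$
nor $x_\epsilon$.

In both cases $X_\epsilon$ is smooth, and
\begin{equation}\label{2.11}
K(x,y):=\E\,X_\epsilon'(x)X_\epsilon(y)=-\frac{\chi((x-y)/\epsilon)}{x-y}+\eta(x),
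\end{equation}
where $\chi$ is smooth, even and bounded, with $\chi(0)=0$ and $\chi(\infty)=1$.
In case (i), $\chi(x)/x$ is the principal value convolution of $1/x$ with
$\rho*\rho$, and $\eta=0$. In case (ii), $\chi=1-R$ and $\eta(x)=(1-R(x))/x$.

The facts we require from the theory of chaos are as follows. For $0<g\le1$ there
are constants $c_\epsilon$ such that $c_\epsilon e^{\sqrt{2g}X_\epsilon(x)}dx$
converges in probability, weakly on compact intervals, to a measure $M_g$. Almost
surely $M_g$ has no atoms and charges every interval. For $g<1$ see
\cite{Ka85,Be17}, and for $g=1$ see \cite{DRSV1,DRSV2,JSW19,Po21}. In case (i),
$c_\epsilon=e^{-g\E X_\epsilon(x)^2}$, multiplied by $\sqrt{\log(1/\epsilon)}$ if
$g=1$. In case (ii), $M_g=e^{\sqrt{2g}Y}M_g^*$, where $M_g^*$ is the stationary
chaos of $X_\epsilon^*$. The mass of a compact interval under $M_g$ in case (i),
and under $M_g^*$, has finite moments of all orders in $(0,1)$.

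We assume $a,b>-1-g$ in case (i) and $a,b\ge0$ in case (ii). Then
$0<\cZ<\infty$ almost surely, so that (\ref{1.3}) defines $\mu$. For negative
exponents this is the usual scaling argument. By (\ref{1.1}), the measure
$M_g(2^{-j}\,\cdot\,)$ has the law of $2^{-j(1+g)}e^{\sqrt{2g}\,\Omega}M_g$, with
$\Omega$ an independent centred normal variable of variance $j\log2$. The
contribution to $\cZ$ from $[2^{-j-1},2^{-j}]$ then has $s$-th moment
$O(2^{-js(a+1+g-gs)})$, which is summable for small $s>0$. The endpoint $1$ is
treated in the same way.

The next proof uses Gaussian integration by parts, as in the derivation of the
Ward identities of Liouville theory \cite{KRV19}. The form of (\ref{2.8}) ensures
that no singular integrals remain.

\begin{proposition}\label{P2.3}
Let $n=0$ or, in case (i), let $n$ be any purely imaginary number. For every
symmetric polynomial $f$, with $\cH[f]$ evaluated on the measure (\ref{1.3}), we
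have
\begin{equation}\label{2.12}
\E\big[\cZ^n\,\cH[f]\big]=0 .
\end{equation}
\end{proposition}

\begin{proof}
For $\delta>0$ introduce
$$
w_\delta(x)=w(x)\Big(\frac x{x+\delta}\Big)^2\Big(\frac{1-x}{1-x+\delta}\Big)^2 .
$$
Since $a,b>-2$, this is continuous on $[0,1]$. Moreover
$$
\tau_\delta:=\frac{(\sigma w_\delta)'}{w_\delta}
=\tau+\frac{2\delta(1-x)}{x+\delta}-\frac{2\delta x}{1-x+\delta}
$$
is continuous on $[0,1]$, is bounded uniformly in $\delta$, and tends to $\tau$
on $(0,1)$. Let $A_\delta$ be $A$ with $\tau$ replaced by $\tau_\delta$. Set
$\gamma=\sqrt{2g}$ and
$$
\varrho=c_\epsilon w_\delta e^{\gamma X_\epsilon},\qquad
Z=\int_0^1\varrho\,dx,\qquad\Pi=\prod_{j=1}^r\varrho(x_j).
$$
As $\sigma w_\delta$ vanishes at the endpoints,
\begin{equation}\label{2.13}
0=\sum_{i=1}^r\int_{[0,1]^r}\partial_i(f_i\Pi)\,dx
=\int_{[0,1]^r}\Big(A_\delta f+\gamma\sum_{i=1}^rX_\epsilon'(x_i)f_i\Big)\Pi\,dx .
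\end{equation}
Multiply by $Z^{n-r}$ and take expectations. At fixed $\epsilon$ the quantity
$Z^{n-r}\Pi$ and its derivatives with respect to $X_\epsilon$ are bounded by a
constant times an exponential of $\|X_\epsilon\|_\infty$. Gaussian integration by
parts is therefore valid, and gives
\begin{multline*}
\E\big[X_\epsilon'(x_i)Z^{n-r}\Pi\big]\\
=\gamma\,\E\Big[Z^{n-r}\Pi\Big(\sum_{j=1}^rK(x_i,x_j)
+(n-r)\int_0^1K(x_i,x_0)\frac{\varrho(x_0)}Z\,dx_0\Big)\Big].
\end{multline*}
Substitute (\ref{2.11}). The terms involving $\eta$ add up to $n\eta(x_i)$, which
is zero by assumption. In what remains the term $j=i$ vanishes. Write
$\chi_{ij}=\chi((x_i-x_j)/\epsilon)$, and for the moment let
$\langle\,\cdot\,\rangle$ refer to the probability measure $\varrho\,dx/Z$.
Pairing the terms $(i,j)$ and $(j,i)$, and symmetrising the last integral in
$x_i$ and $x_0$, turns (\ref{2.13}) into
\begin{equation}\label{2.14}
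\E\,Z^n\Big\langle A_\delta f-2g\sum_{1\le i<j\le r}\chi_{ij}\frac{f_i-f_j}{x_i-x_j}
+g(r-n)\sum_{i=1}^r\chi_{i0}\frac{f_i-f_i|_{x_i=x_0}}{x_i-x_0}\Big\rangle=0 .
\end{equation}

All the quotients here are polynomials, and $|Z^n|=1$. Let $\epsilon\to0$. Then
$Z$ and $\varrho\,dx/Z$ converge in probability to the quantities (\ref{1.3})
formed with $w_\delta$. The factors $\chi_{ij}$ are bounded, and tend to $1$
uniformly on $|x_i-x_j|>h$ for each $h>0$. The upper limit of the expected mass
of the closed set $|x_i-x_j|\le h$ is at most its expected mass under the
limiting product measure. This tends to zero with $h$, because $M_g$ has no
atoms. So (\ref{2.14}) holds for the limiting measure, with every $\chi_{ij}$
replaced by $1$.

Finally let $\delta\to0$. Since $w_\delta\uparrow w$ on $(0,1)$ and $\cZ<\infty$,
the partition functions converge to $\cZ$ and the normalised measures converge to
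$\mu$ in total variation. Bounded convergence gives (\ref{2.12}).
\end{proof}

\subsection{The law of the chaos}
Comparing the two solutions of the recurrence gives the first main result.

\begin{proposition}\label{P2.4}
Let $0<g\le1$. In both cases (i) and (ii), the canonical moments of $\mu$ are
independent and distributed according to (\ref{1.7}). In particular, (\ref{1.5})
holds. In case (i) we have more generally
\begin{equation}\label{2.15}
\E\big[\cZ^n\Phi(\mu)\big]=\E[\cZ^n]\;\cE[\Phi],\qquad\Phi\in\cP,
\end{equation}
for all purely imaginary $n$, and for every real $n$ such that $\E\cZ^n<\infty$
and all the $s_k,t_k$ are positive.
\end{proposition}

\begin{proof}
Take $n$ as in Proposition \ref{P2.3}. Since $a,b>-1-g$, all $s_k,t_k$ have
positive real part, so $\cE$ is well defined. By Propositions \ref{P2.3} and
\ref{P2.2}, both sides of (\ref{2.15}) are linear functionals which vanish on
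every $\cH[f]$. They agree at $\Phi=1$, so they are equal by Proposition
\ref{P2.1}.

For $n=0$, $\cE$ is the expectation for the random measure with independent
canonical moments (\ref{1.7}). The variables $m_k$ are bounded, so their mixed
moments determine their joint law, and hence the law of $\mu$. Now (\ref{1.5})
follows from (\ref{2.7}).

For real $n$ as stated, the difference of the two sides of (\ref{2.15}) is
analytic in the vertical strip between $0$ and $n$, and continuous on its
closure. It vanishes on the imaginary axis, and so vanishes identically by the
reflection principle.
\end{proof}

Each of the parameters (\ref{2.5}) depends on $n$ only through the term $-n$.
This allows the dependence between $\cZ$ and $\mu$ to be made explicit.

\begin{corollary}\label{C2.5}
In case (i), set $\ell_k=-\log(p_k(1-p_k))$. The series
$\Lambda=\sum_k(\ell_k-\E\ell_k)$ converges almost surely, and $\cZ e^{-\Lambda}$
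is independent of $\mu$.
\end{corollary}

\begin{proof}
With $s_k,t_k$ taken at $n=0$ and $\psi_1$ the trigamma function,
$$
\mathrm{Var}\,\ell_k=\psi_1(s_k)+\psi_1(t_k)-4\psi_1(s_k+t_k)=O(k^{-2}),
$$
because $s_k,t_k\sim k/(2g)$ and $s_k-t_k$ is bounded. So the partial sums
$\Lambda_l$ converge. Let $n$ be purely imaginary. Each $\E e^{n\ell_k}$ is a
ratio of beta functions and so is non-zero, while
$\E e^{n(\ell_k-\E\ell_k)}=1+O(k^{-2})$. Hence $\E e^{n\Lambda}\ne0$.

If $\Phi$ is a polynomial in $m_1,\dots,m_l$, then (\ref{2.6}) shows that
$\cE[\Phi]=\E[e^{n\Lambda_l}\Phi]/\E e^{n\Lambda_l}$. Such $\Phi$ are dense in
the continuous functions of $m_1,\dots,m_l$. Thus (\ref{2.15}) says that
$$
\E[\cZ^n\mid m_1,\dots,m_l]=e^{n\Lambda_l}\,\E\cZ^n/\E e^{n\Lambda_l}.
$$
Letting $l\to\infty$, we conclude that $\E[(\cZ e^{-\Lambda})^n\mid\mu]$ is the
constant $\E\cZ^n/\E e^{n\Lambda}$. This is the stated independence.
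\end{proof}

\begin{remark}
1.~The centre of mass of $\mu$ is $p_1$, and so is exactly beta distributed. The
variance of $\mu$ is $p_1(1-p_1)p_2$.\\
2.~For real $n$, the parameters (\ref{2.5}) are all positive precisely when
$$
n<\min\big(1/g,\ 1+(1+a)/g,\ 1+(1+b)/g\big).
$$
For $g<1$ this is the range in which $\E\cZ^n$ is finite \cite{RZ20}. The
evaluation of $\E\cZ^n$ in \cite{RZ20}, together with Corollary \ref{C2.5}, then
specifies the law of the unnormalised measure $wM_g$. Corollary \ref{C2.5} is the
counterpart of the product formula for the total mass on the circle in
\cite{CN19}.
\end{remark}

\section{The position of the maximum}\label{S3}
\subsection{Freezing}
From now on we use the regularisation (ii). Set
$$
h_\epsilon=\sqrt2\log\frac1\epsilon-\frac3{2\sqrt2}\log\log\frac1\epsilon .
$$
The freezing theorem of \cite{MRV16} states that for each $\gamma>\sqrt2$ there
is a constant $C_\gamma>0$ such that, for all continuous $\varphi\ge0$ of compact
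support,
\begin{equation}\label{3.1}
\lim_{\epsilon\to0}\E\exp\Big(-\frac1\epsilon\int\varphi\,
e^{\gamma(X_\epsilon^*-h_\epsilon)}dx\Big)
=\E\exp\Big(-C_\gamma\int\varphi^{\sqrt2/\gamma}\,dM_1^*\Big).
\end{equation}
Since $M_1^*$ has no atoms, approximation from above and below extends this to
piecewise continuous $\varphi$. To pass from (\ref{3.1}) to the maximum we must
interchange the limits $\epsilon\to0$ and $\gamma\to\infty$.

\begin{proposition}\label{P3.1}
Let $I$ be a compact interval, and let $w$ be continuous on $I$ and positive in
its interior. Let $\mu$ be the probability measure on $I$ proportional to $wM_1$.
Let $x_\epsilon$ be a point of $I$ maximising $X_\epsilon+2^{-1/2}\log w$. Then
$x_\epsilon$ converges in law to a variable $x_*$ with
$\Pr(x_*\in\cdot\,)=\E\,\mu(\,\cdot\,)$. For each fixed $\gamma>\sqrt2$, the same
is true of a point drawn from the density on $I$ proportional to
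$\exp\gamma(X_\epsilon+2^{-1/2}\log w)$.
\end{proposition}

\begin{proof}
We condition on $Y$ throughout; the conditioning is removed at the end by bounded
convergence. Split $I$ at an interior point into closed intervals $I_1$ (on the
left) and $I_2$. Set $q=w^{1/\sqrt2}e^Y$ and $\nu_i=\int_{I_i}w\,dM_1$. For
$y\in I/\epsilon$ define
$$
\psi(y)=e^{X_\epsilon^*(\epsilon y)-h_\epsilon},\qquad
\Psi(y)=\psi(y)q(\epsilon y),
$$
and let
$$
Z_{\gamma,i}=\int_{I_i/\epsilon}\Psi^\gamma\,dy,\qquad
H_i=\max_{I_i/\epsilon}\log\Psi .
$$
Write $\alpha=\sqrt2/\gamma$. Since $q^{\sqrt2}M_1^*=wM_1$, (\ref{3.1}) gives the
convergence in law
\begin{equation}\label{3.2}
(Z_{\gamma,1},Z_{\gamma,2})\to
\big((C_\gamma\nu_1)^{1/\alpha}S_1,\ (C_\gamma\nu_2)^{1/\alpha}S_2\big).
\end{equation}
Here $S_1,S_2$ are independent of each other and of $M_1$, with
$\E e^{-sS_i}=e^{-s^\alpha}$. Given $M_1$, the limit is a pair of increments of a
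stable subordinator over intervals with lengths in the ratio $\nu_1:\nu_2$. By
exchangeability of increments,
$$
\E\frac{Z_{\gamma,1}}{Z_{\gamma,1}+Z_{\gamma,2}}\to
\E\frac{\nu_1}{\nu_1+\nu_2}=\E\,\mu(I_1).
$$
This proves the last statement.

Next we control the regularity of $\psi$. Put $D(x)=\epsilon(X_\epsilon^*)'(x)$
and $G(x)=e^{2X_\epsilon^*(x)}/\int_Ie^{2X_\epsilon^*}$, so that
$$
\int(\psi')^2\,dy=\int\psi^2\,dy\,\int_ID(x)^2G(x)\,dx .
$$
From (\ref{2.10}), $\E D(x)^2\le|R''(0)|/2$, and the function
$\theta(x')=\E D(x)X_\epsilon^*(x')$ is bounded by $\|R'\|_\infty$. Let
$\partial_\theta$ denote differentiation with respect to $X_\epsilon^*$ in the
direction $\theta$. Then $\partial_\theta^2G(x)\le16\|\theta\|_\infty^2G(x)$. Two
Gaussian integrations by parts give
$$
\E[D^2G]=\E[D^2]\,\E[G]+\E[\partial_\theta^2G]
\le\big(|R''(0)|/2+16\|R'\|_\infty^2\big)\E[G].
$$
As $\int_IG=1$, the mean of $\int_ID^2G$ is bounded uniformly in $\epsilon$. Also
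$\int\psi^2$ is tight, by (\ref{3.1}) with $\gamma=2$. Hence $\int(\psi')^2$ is
tight. By the Cauchy--Schwarz inequality, so are $\sup\psi$ and the H\"older
constant of $\psi$ with exponent $1/2$. Because $q$ is uniformly continuous, it
follows that for each $\delta>0$,
\begin{equation}\label{3.3}
\lim_{h\to0}\limsup_{\epsilon\to0}
\Pr\Big(\sup_{|y-y'|\le h}|\Psi(y)-\Psi(y')|>\delta\Big)=0 .
\end{equation}

For $\gamma>2$ we have $Z_{\gamma,i}\le e^{(\gamma-2)H_i}Z_{2,i}$. Taking
$\gamma=3$ and using (\ref{3.2}) shows that $e^{-H_i}$ is tight. Fix $\delta>0$.
By this tightness and (\ref{3.3}) there is an $h>0$ such that, for small
$\epsilon$ and with probability at least $1-\delta$, we have
$\Psi\ge e^{H_i-\delta}$ on a subinterval of $I_i/\epsilon$ of length $h$. On
this event
$$
-\delta+\frac{\log h}\gamma\le\frac1\gamma\log Z_{\gamma,i}-H_i
\le\frac1\gamma\log\big(Z_{2,i}e^{-2H_i}\big).
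$$
So $\gamma^{-1}\log Z_{\gamma,i}-H_i$ tends to zero in probability when first
$\epsilon\to0$ and then $\gamma\to\infty$.

As $\alpha\to0$, the $S_i^{-\alpha}$ converge in law to independent standard
exponential variables $E_i$, since
$\E S_i^{-\alpha s}=\Gamma(1+s)/\Gamma(1+\alpha s)$. With (\ref{3.2}) this gives
the convergence in law
$$
\sqrt2\,(H_1-H_2)\to\log(\nu_1/E_1)-\log(\nu_2/E_2).
$$
The limit has no atom at zero, and is positive with probability
$\E[\nu_1/(\nu_1+\nu_2)]$. The event $x_\epsilon\in I_1$ contains the event
$H_1>H_2$, and is contained in the event $H_1\ge H_2$. Therefore
$\Pr(x_\epsilon\in I_1)\to\E\,\mu(I_1)$.
\end{proof}

\subsection{Moments}
We can now give the second main result.

\begin{proposition}\label{P3.2}
Let $a,b\ge0$, and let $x_\epsilon$ maximise (\ref{1.2}) on $[0,1]$. Then
$x_\epsilon$ converges in law to a point $x_*$ drawn from the random measure
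whose canonical moments are independent, with
\begin{equation}\label{3.4}
p_{2j-1}\sim\Beta(j+a+1,\,j+b+1),\qquad p_{2j}\sim\Beta(j,\,j+a+b+3).
\end{equation}
Furthermore, (\ref{1.6}) holds for every positive integer $k$.
\end{proposition}

\begin{proof}
The first statement follows from Proposition \ref{P3.1} and the case $g=1$ of
Proposition \ref{P2.4}. The $x_\epsilon$ are bounded, so their moments converge
to $\E x_*^k=\E m_k$. By (\ref{2.7}) this equals $J_k(0,-2,a,b)$.
\end{proof}

Each moment is thus a finite sum of products of beta moments. For example, from
$m_1=p_1$ and $m_2=p_1^2+p_1(1-p_1)p_2$,
$$
\E x_*=\frac{a+2}{a+b+4},\qquad
\E x_*^2=\frac{a+2}{(a+b+4)(a+b+5)}\Big(a+3+\frac{b+2}{a+b+5}\Big).
$$
The formulas simplify in the symmetric case.

\begin{corollary}\label{C3.3}
Let $a=b\ge0$ and $c=2a+5$. The odd moments of $2x_*-1$ vanish, and
\begin{equation}\label{3.5}
\E(2x_*-1)^2=\frac{2c-1}{c^2},\qquad
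\E(2x_*-1)^4=\frac{11c^3+11c^2+2c-6}{c^2(c+1)(c+2)^2}.
\end{equation}
\end{corollary}

\begin{proof}
Reflection of a measure about $1/2$ replaces $p_{2j-1}$ by $1-p_{2j-1}$ and fixes
$p_{2j}$, so the law of $x_*$ is symmetric. Put $u_k=2p_k-1$. By (\ref{2.2}), in
the variable $2x-1$ the first diagonal entries $d_j$ and off-diagonal entries
$e_j$ of the Jacobi matrix are given by
\begin{gather*}
d_1=u_1,\qquad d_2=(1-p_2)u_3-p_2u_1,\\
e_1^2=(1-u_1^2)p_2,\qquad e_2^2=(1-p_2)(1-u_3^2)p_4 .
\end{gather*}
The second and fourth moments of the measure are
\begin{equation}\label{3.6}
d_1^2+e_1^2,\qquad d_1^4+(3d_1^2+2d_1d_2+d_2^2)e_1^2+e_1^4+e_1^2e_2^2 .
\end{equation}
By (\ref{3.4}), $u_1$ and $u_3$ are symmetric, with $\E u_1^2=1/c$,
$\E u_1^4=3/(c(c+2))$ and $\E u_3^2=1/(c+2)$. Also $p_2\sim\Beta(1,c-1)$ and
$p_4\sim\Beta(2,c)$. Averaging (\ref{3.6}) gives (\ref{3.5}).
\end{proof}

\begin{remark}
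1.~For $a=b=0$ we obtain
$$
\E x_*=\frac12,\qquad\E x_*^2=\frac{17}{50},\qquad
\E x_*^3=\frac{13}{50},\qquad\E x_*^4=\frac{311}{1470},
$$
as predicted in \cite{FLD16} for fractional Brownian motion with Hurst index
zero. For comparison, the arcsine law has second moment $3/8$.\\
2.~For $a=b=1$ the values in (\ref{3.5}) are $13/49$ and $20/147$. These are the
numbers predicted in \cite{FLD16} for the GUE characteristic polynomial. To
deduce that prediction from Proposition \ref{P2.4}, what is needed is the
analogue of Proposition \ref{P3.1} for the GUE.
\end{remark}

\section{The Gaussian and Laguerre weights}\label{S4}
In the regularisation (ii) the chaos is defined on the whole line, so the
Gaussian and Laguerre weights can be reached as limits of the Jacobi weight. We
first note that, almost surely, $Y(x)=O(\log|x|)$ and $M_g([j,j+1])$ grows at
most polynomially in $|j|$. Both follow from the Borel--Cantelli lemma. For the
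first, $Y(j)$ has variance $O(\log|j|)$ and $Y'$ is a smooth stationary Gaussian
process. For the second, $M_g^*$ is stationary and $M_g^*([0,1])$ has a finite
moment of positive order. Consequently the measures below have moments of all
orders. We write $\Gamma_s$ for a gamma variable of shape $s$ and unit scale.

\begin{proposition}\label{P4.1}
Let $0<g\le1$. The probability measure on $\R$ proportional to
$e^{-x^2/2}M_g(dx)$ is the spectral measure of a semi-infinite Jacobi matrix with
independent entries
\begin{equation}\label{4.1}
d_j\sim\mathrm N(0,g),\qquad e_j^2\sim g\,\Gamma_{j/g}\qquad(j\ge1),
\end{equation}
where the second argument of $\mathrm N$ is the variance. For $a\ge0$, the
probability measure on $(0,\infty)$ proportional to $x^ae^{-x}M_g(dx)$ has
independent coefficients in the continued fraction (\ref{2.1}), with
\begin{equation}\label{4.2}
\zeta_{2j-1}\sim g\,\Gamma_{1+(j+a)/g},\qquad\zeta_{2j}\sim g\,\Gamma_{j/g}.
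\end{equation}
\end{proposition}

\begin{proof}
The form of (\ref{2.11}) is preserved by affine changes of variable, so
Proposition \ref{P2.4} holds on any compact interval. Apply it on $[-L,L]$ with
the weight $(1-x^2/L^2)^{L^2/2}$, for which $a=b=L^2/2$. This weight is bounded
by $e^{-x^2/2}$ and converges to it as $L\to\infty$. So all moments of the
normalised measure converge almost surely. The limit has infinite support, and
hence the entries of the Jacobi matrix converge too. By (\ref{2.2}) these are
$$
d_j=L(2\zeta_{2j-2}+2\zeta_{2j-1}-1),\qquad e_j^2=4L^2\zeta_{2j-1}\zeta_{2j}.
$$
According to (\ref{1.7}), the independent variables $L(2p_{2j-1}-1)$ and
$L^2p_{2j}$ converge in law to $\mathrm N(0,g)$ and $g\Gamma_{j/g}$. This gives
(\ref{4.1}). Almost surely $\sum_j1/e_j=\infty$, so by Carleman's criterion the
matrix is essentially self-adjoint and determines the measure.

For (\ref{4.2}), use $[0,L]$ with the weight $x^a(1-x/L)^L$, for which $b=L$. The
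continued fraction coefficients are $L$ times those on $[0,1]$. By (\ref{1.7}),
$Lp_{2j-1}$ and $Lp_{2j}$ converge in law to the variables in (\ref{4.2}).
\end{proof}

\begin{corollary}\label{C4.2}
The position of the maximum over $\R$ of $X_\epsilon(x)-x^2/(2\sqrt2)$ converges
in law to a point $x_*$ drawn from the spectral measure of (\ref{4.1}) with
$g=1$. In particular, $\E x_*^2=2$ and $\E x_*^4=11$.
\end{corollary}

\begin{proof}
On $[0,1]$ the covariance of $X_\epsilon^*$ differs from
$-\log\max(\epsilon,|x-y|)$ by a bounded amount, and its increments have variance
$O(|x-y|/\epsilon)$ for $|x-y|\le\epsilon$. Under these conditions, Acosta
\cite[Theorem 1.1]{Ac14} shows that
$$
\Pr\big(|\max_{[0,1]}X_\epsilon^*-h_\epsilon|>z\big)\le Ce^{-c'z}\qquad(z\ge0)
$$
for constants $C,c'>0$ and all small $\epsilon$. Apply this on each $[j,j+1]$
with $z=|j|$, and recall that $Y(x)=O(\log|x|)$. It follows that the maximum is
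attained, and that it lies in $[-L,L]$ with probability tending to one as
$L\to\infty$, uniformly in small $\epsilon$. Now use Proposition \ref{P3.1} on
$[-L,L]$ with $w=e^{-x^2/2}$, let $L\to\infty$, and apply Proposition \ref{P4.1}.
The two moments are the averages of (\ref{3.6}).
\end{proof}

\begin{remark}
1.~The matrix (\ref{4.1}) is $\sqrt g$ times the tridiagonal model of Dumitriu
and Edelman \cite{DE02} with $\beta=2/g$, read in order of increasing
off-diagonal entries and continued indefinitely. Its spectral type was studied by
Breuer, Forrester and Smilansky \cite{BFS07}. Proposition \ref{P4.1} identifies
the spectral measure itself for all $\beta\ge2$.\\
2.~For the Burgers equation with initial potential (\ref{1.1}), the Cole--Hopf
formula gives the velocity at a point as a multiple of the centre of mass of the
Gibbs measure with Gaussian weight. Here $g\le1$ corresponds to viscosity at or
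above its critical value. The centre of mass is $d_1$, so the velocity is then
exactly Gaussian. At zero viscosity the velocity is a multiple of $x_*$, which by
Corollary \ref{C4.2} has fourth cumulant $-1$ and so is not Gaussian. This
contrast between the two phases was predicted in \cite{FLR10}.
\end{remark}

\end{document}
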